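\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\oM{\overline{\mathcal{M}}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cU{\mathcal{U}}
\def\cI{\mathcal{I}}
\def\rt{\mathrm{rt}}
\def\ev{\mathrm{ev}}
\def\vir{\mathrm{vir}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\m{\mathfrak{m}}
\def\mb{\overline{\mathfrak{m}}}
\def\Ab{\overline{A}}
\def\la{\langle}
\def\ra{\rangle}
\def\qed{{\hfill $\Diamond$}\medskip}
\def\pf{\noindent{\em Proof.}\ }

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}

\title{Gromov-Witten classes beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gromov-Witten classes of a nonsingular projective variety $X$ are
expected to be tautological. We prove the expectation for every $X$ on the
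moduli of curves with rational tails, in cohomological degrees less than
$\frac43(g-1)$. The range is twice the stable range. If $X$ has no odd
cohomology and the generic quantum algebra of $X$ has no local factor of
dimension 2, the result holds in all degrees less than $2g-2$, hence in every
degree where the tautological ring of $\cM_g$ is nonzero.

Both statements hold for arbitrary cohomological field theories with unit.
They follow from a gap theorem which complements the Givental-Teleman
classification: a theory with no generically semisimple factor vanishes on
$\overline{\mathcal{M}}_{g,n}$ in the above degrees.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

\subsection{Tautological rings}

Let $RH^*(\oM_{g,n})\subset H^*(\oM_{g,n},\Q)$ be the tautological
cohomology of the moduli space of stable curves. The inclusion is strict in
general \cite{GP2,vZ}. Nevertheless, all the push-forwards of virtual
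classes of nonsingular projective targets which have been determined are
tautological. The model result concerns the double ramification cycle, which
was proven tautological by Faber and Pandharipande \cite{FP} and calculated
by Janda, Pandharipande, Pixton, and Zvonkine \cite{JPPZ}.

Levine and Pandharipande \cite{LP} speculated that the Gromov-Witten classes
of {\em every} nonsingular projective variety are tautological in
cohomology. The known cases include toric varieties \cite{GP}, curves
\cite{J}, complete intersections \cite{ABPZ}, and varieties with generically
semisimple quantum cohomology \cite{Tel}. See \cite{Ran} for a recent survey.
Each proof requires a special feature of the target: a torus action, a good
degeneration, or semisimplicity.

For an arbitrary target, we may appeal to the topology of the moduli space.
By Harer stability \cite{Bol} and the Madsen-Weiss theorem \cite{MW},
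$H^k(\cM_g)$ is tautological in the {\em stable range}
$$k\leq \tfrac23(g-1)\, .$$
The tautological ring of $\cM_g$, however, extends to degree $2g-4$ and
vanishes beyond \cite{Loo}. Our subject is the interval between these bounds.

\subsection{Gromov-Witten classes}

Degree will always mean cohomological degree. Let
$\cM^{\rt}_{g,n}\subset\oM_{g,n}$ be the moduli space of curves with
rational tails: stable curves with a nonsingular component of genus $g$. A
class on $\cM_{g,n}^{\rt}$ is {\em tautological} if it is the restriction of
an element of $RH^*(\oM_{g,n})$.

Let $X$ be a nonsingular complex projective variety, and let $\beta$ be a
curve class modulo torsion. For homogeneous $\gamma_i\in H^*(X,\Q)$, consider
\begin{equation}\label{gw}
\epsilon_*\Big(\prod_{i=1}^{n+m}\ev_i^*(\gamma_i)\cap
[\oM_{g,n+m}(X,\beta)]^{\vir}\Big)\ \in H^k(\oM_{g,n})\, ,
\end{equation}
where $\epsilon$ forgets the map and the last $m\geq0$ markings. We assume
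the classes $\gamma_{n+1},\ldots,\gamma_{n+m}$ are even. The first $n$
insertions are arbitrary.

The {\em generic quantum algebra} of $X$ is the big quantum cohomology ring
over the algebraic closure of the fraction field of the ring of Novikov and
even bulk parameters. It is a product of local algebras.

\begin{theorem}\label{T1}
Let $g\geq2$. The restriction of the class \eqref{gw} to $\cM_{g,n}^{\rt}$
is tautological in each of the following cases:
\begin{enumerate}
\item[(i)] $k<\frac43(g-1)$,
\item[(ii)] $k<2g-2$, $X$ has no odd cohomology, and the generic quantum
algebra of $X$ has no local factor of dimension $2$.
\end{enumerate}
\end{theorem}

No hypothesis on $X$ is made in (i). The range of (ii) ends in a degree where
non-tautological cycles are known to occur: the bielliptic locus in
$\cM_{12}$ has degree $22=2g-2$ \cite{vZ}.

Theorem \ref{T1} falls short of the full speculation of \cite{LP}. We prove
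nothing about degrees $k\geq 2g-2$, and we do not show the classes are
tautological on all of $\oM_{g,n}$.

\subsection{Cohomological field theories}

\subsubsection{Definitions}

Let $K$ be a field of characteristic 0. Let $V$ be a finite dimensional
$\Z/2$-graded $K$-vector space with an even, nondegenerate, supersymmetric
form $\eta$ and an even vector $1$. A {\em cohomological field theory}
(CohFT) is a system of even $S_n$-equivariant maps
$$\Omega_{g,n}:V^{\otimes n}\to H^*(\oM_{g,n},K)\, ,\qquad 2g-2+n>0\, ,$$
satisfying the following axioms \cite{KM,PPZ}:
\begin{enumerate}
\item[$\bullet$] the pull-back of $\Omega_{g,n}$ by a gluing map is obtained
by inserting the bivector $\eta^{-1}$ at the two branches of the node,
\item[$\bullet$] $\Omega_{g,n+1}(v_1,\ldots,v_n,1)=
\pi^*\Omega_{g,n}(v_1,\ldots,v_n)$ and $\Omega_{0,3}(a,b,1)=\eta(a,b)$.
\end{enumerate}
The formula $\eta(ab,c)=\Omega_{0,3}(a,b,c)$ makes $V$ a supercommutative
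Frobenius algebra. Vectors are taken of pure parity, and Koszul signs are
suppressed. We write
$$\la v_1,\ldots,v_n\ra=\int_{\oM_{0,n}}\Omega_{0,n}(v_1,\ldots,v_n)\, .$$

\subsubsection{The generic algebra}

Let $\tau=\sum t_ae_a$ be the general even vector of $V$. The {\em shift}
$$\Omega^\tau_{g,n}(v_1,\ldots,v_n)=\sum_{m\geq0}\frac1{m!}\,
\pi_{m*}\,\Omega_{g,n+m}(v_1,\ldots,v_n,\tau,\ldots,\tau)$$
is a CohFT with coefficients in $K[[t]]$. Here, $\pi_m$ forgets the last $m$
markings. We view $\Omega^\tau$ as a CohFT over the algebraic closure $L$ of
the fraction field of $K[[t]]$. The associated Frobenius algebra is the
{\em generic algebra} of $\Omega$.

For a local Frobenius algebra $A$ of dimension at least 2, let
$$c(A)=\begin{cases}1&\text{if $A$ is purely even and $\dim A\geq3$,}\\
\frac23&\text{otherwise.}\end{cases}$$
Let $c(\Omega)$ be the minimum of $c(A)$ over the local factors of dimension
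at least 2 of the generic algebra. If there are none, let $c(\Omega)=1$.

\begin{theorem}\label{T2}
Let $\Omega$ be a CohFT, and let $g\geq2$. In degrees less than
$2c(\Omega)(g-1)$, the restrictions of $\Omega_{g,n}$ and
$\Omega^\tau_{g,n}$ to $\cM^{\rt}_{g,n}$ are tautological.
\end{theorem}

If the generic algebra has a factor of dimension 1, then $\Omega^\tau$ has
nonzero classes of degree 0 in every genus. Our main result is a gap theorem
in the opposite case.

\begin{theorem}\label{T3}
Let $\Omega$ be a CohFT whose generic algebra has no factor of dimension $1$.
Then $\Omega_{g,n}$ and $\Omega^\tau_{g,n}$ vanish on $\oM_{g,n}$ in degrees
less than $2c(\Omega)(g-1)$.
\end{theorem}

No Euler field, grading, or convergence is assumed. The CohFT axioms alone
can not yield Theorem \ref{T2} in all degrees: Pandharipande and Zvonkine
\cite{PZ} have constructed CohFTs with non-tautological values.

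\subsection{Basic examples}

\noindent$\bullet$ The degree 0 Gromov-Witten theory of a curve $C$ has a
local generic algebra. The class without insertions is
$$(-1)^{g-1}\chi(C)\,\lambda_{g-1}\in H^{2g-2}(\oM_g)\, .$$
So no vanishing valid for all theories as in Theorem \ref{T3} can extend to
degree $2g-2$.

\medskip
\noindent$\bullet$ Witten's 3-spin theory has a local algebra at $\tau=0$
and has nonzero classes of degree close to $\frac23g$. The generic algebra is
semisimple \cite{PPZ}. The hypothesis of Theorem \ref{T3} must therefore be
imposed at the generic point.

\subsection{Strategy of proof}

After the action of an $R$-matrix, the generic shift of a CohFT is a direct
sum of theories with local generic algebras (Section \ref{S2}). The summands
of rank 1 are tautological by Teleman's theorem. For every other summand,
with algebra $A$, we find weights $q(v)\in[0,1]$ for which
$\Omega_{g,n}(v_1,\ldots,v_n)$ vanishes in degrees less than
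$$2c(A)\Big(g-1+\sum_i q(v_i)\Big)\, .$$
The bound imitates the degree axiom of a homogeneous theory of conformal
dimension $c(A)$ and is compatible with gluing. There are three steps.

\medskip
\noindent$\bullet$ The weights come from a filtration of $A$ of minimal norm,
in the manner of Kempf \cite{Kempf}. Minimality forces the generators of $A$
to have weight at most $\frac12$ when $\dim A\geq 3$ (Section \ref{S3}).

\medskip
\noindent$\bullet$ In genus 0, the bound follows from the WDVV equations
and, in the even case, from a Griffiths transversality property of the
filtration (Section \ref{S4a}).

\medskip
\noindent$\bullet$ In higher genus, a first counterexample vanishes on the
boundary of $\cM^{\rt}_{g,n}$. Harer's calculation of the cohomological
dimension of the mapping class group then limits the number of generators
which can be inserted (Sections \ref{S1} and \ref{S4b}).

\medskip
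The use of Harer's theorem to study classes which vanish on the boundary is
due to Arbarello and Cornalba \cite{AC}. Degree bounds for homogeneous
theories were exploited by Faber, Shadrin, and Zvonkine \cite{FSZ}. Our
reduction to generators in genus 0 is the argument of the first
reconstruction theorem of Kontsevich and Manin \cite{KM}. The decomposition
of Section \ref{S2} is an all genus form of the decompositions of
\cite{Her,HYZZ} and generalizes part of \cite{Tel}.

\section{Classes vanishing on the boundary}\label{S1}

\subsection{Fiber products of the universal curve}

Let $g\geq1$. Let $\cC\to\cM_{g,1}$ be the universal curve with section
$x_0$. The fiber product $\cC^n$ over $\cM_{g,1}$ parameterizes $n$ further
points $x_1,\ldots,x_n$ and has dimension $3g-2+n$. Let
$$p_i:\cC^n\to\cC^{n-1}\, ,\qquad \Delta_{ij}:\cC^{n-1}\to\cC^n$$
be the map forgetting $x_i$ and the inclusion of the locus $x_i=x_j$.

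A class of degree $m$ on a nonsingular Deligne-Mumford stack $Y$ is
{\em pure} if it lies in $W_mH^m(Y)$. Pure classes are preserved by pull-back
and proper push-forward. We require two results of Deligne \cite{D}:
\begin{enumerate}
\item[$\bullet$] a pure class on an open substack of $Y$ extends to a pure
class on $Y$,
\item[$\bullet$] a class on $\oM_{g,n}$ which vanishes on the complement of a
union of boundary divisors is a sum of push-forwards by the corresponding
gluing maps.
\end{enumerate}
We call $\alpha\in H^*(\cC^n)$ {\em reduced} if $p_{i*}\alpha=0$ for
$1\leq i\leq n$.

\begin{lemma}\label{red}
Every pure class on $\cC^n$ is the sum of a pure reduced class and of classes
$\Delta_{0i*}\alpha_i$ with $\alpha_i$ pure. Reduced classes of degree greater
than $4g-3+n$ vanish. Reduced $S_n$-invariant classes of degree greater than
$6g-3$ vanish.
\end{lemma}

\pf The operators $\Delta_{0i*}p_{i*}$ are commuting idempotents, which gives
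the first claim. Let $\cU=\cC\setminus x_0$. Since $p_{i*}\Delta_{0i*}$ is
the identity, the Gysin sequences of the divisors $\Delta_{0i}$ split.
Removing the divisors one at a time, we see the reduced classes inject into
$H^*(\cU^n)$.

The fiber $U^n$ of $\cU^n\to\cM_{g,1}$ has no cohomology above degree $n$.
The $S_n$-invariant cohomology is $\bigoplus_{j\leq n}\Lambda^jH^1(U)$ and
vanishes above degree $2g$. By Harer's theorem \cite{Har}, local systems of
$\Q$-vector spaces on $\cM_{g,1}$ have no cohomology above degree $4g-3$. We
conclude by the Leray spectral sequence. \qed

\subsection{Merging markings}

Fix a CohFT $\Omega$, a genus $g\geq1$, and a degree $k$. Let
$$\nu=k-2g+1\, .$$
For a tuple $v=(v_0,\ldots,v_n)$ of vectors, let $\mu(v)$ be the degree $k$
part of $\Omega_{g,n+1}(v)$. Let $v^{ij}$ be the tuple obtained by
{\em merging} $v_i$ and $v_j$: we replace $v_i$ by $v_iv_j$ and delete $v_j$.
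Let $D_S\subset\oM_{g,n+1}$ be the divisor of curves with a rational tail
carrying the markings $S$.

A set $\cI$ of nonempty tuples is {\em rigid} if it is closed under
permutations and merging, and if every $v\in\cI$ satisfies:
\begin{enumerate}
\item[(i)] $\mu(v)$ pulls back to 0 on all boundary divisors other than
the $D_S$,
\item[(ii)] the pull-back of $\mu(v)$ to $D_S$ has no K\"unneth component of
positive degree on the rational tail.
\end{enumerate}
By the splitting axiom, the pull-back in (ii) is then $\mu(v^S)\otimes1$,
where $v^S$ is obtained by merging all the entries in $S$.

Let $b:\cM^{\rt}_{g,n+1}\to\cC^n$ contract the rational tails. For $v\in\cI$
and a pure class $\alpha$ on $\cC^n$ of degree $2(3g-2+n)-k$, define
$$\Phi(v;\alpha)=\int_{\oM_{g,n+1}}\mu(v)\cdot\overline\alpha\, ,$$
where $\overline\alpha$ is an extension of $b^*\alpha$. By (i), the integral
is independent of the extension. We write $\Phi(v)\neq0$ if
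$\Phi(v;\alpha)\neq0$ for some $\alpha$.

\begin{prop}\label{merge}
Let $\cI$ be rigid, and let $v=(v_0,\ldots,v_n)\in\cI$.
\begin{enumerate}
\item[(a)] If $v$ is a shortest tuple of $\cI$ with $\mu(v)\neq0$, then
$\Phi(v)\neq0$.
\item[(b)] $\Phi(v;\Delta_{ij*}\alpha)=\Phi(v^{ij};\alpha)$. In particular,
$\Phi(v^{ij})\neq0$ implies $\Phi(v)\neq0$.
\item[(c)] If $\Phi(v)\neq0$ and $n>\nu$, then $n\geq1$ and
$\Phi(v^{0i})\neq0$ for some $i$.
\item[(d)] Suppose $V$ is even, $n=\nu\geq1$, and $\alpha$ is reduced. If
$(v_0,a,a',v_2,\ldots,v_n)$ lies in $\cI$, then
$$\Phi(v_0,aa',v_2,\ldots;\alpha)=\Phi(v_0a,a',v_2,\ldots;\alpha)
+\Phi(v_0a',a,v_2,\ldots;\alpha)\, .$$
\end{enumerate}
\end{prop}

\pf In (a), $\mu(v)$ vanishes on every boundary divisor. By Poincar\'e
duality, $\mu(v)$ pairs nontrivially with some class. The pairing depends
only on the restriction of that class to $\cM_{g,n+1}$. The restriction is
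pure, so extends to a pure class on $\cC^n$.

For (b), we have
$$b^*\Delta_{ij*}\alpha=\sum_{S\supset\{i,j\}}[D_S]\cdot b^*p_j^*\alpha\, .$$
The term $S=\{i,j\}$ contributes $\Phi(v^{ij};\alpha)$. If $|S|\geq3$, the
rational tail has moduli. On $D_S\cap\cM_{g,n+1}^{\rt}$, both $\mu(v)$ and
$b^*p_j^*\alpha$ are pulled back from the genus $g$ factor. By condition (i)
for $v^S$, the term contributes 0.

The inequality $n>\nu$ is equivalent to $2(3g-2+n)-k>4g-3+n$. So (c) follows
from Lemma \ref{red} and (b).

In (d), $\alpha$ has degree $4g-3+n$. Let the points of $\cC^{n+1}$ carrying
$a$ and $a'$ be indexed by $1$ and $1'$. The class
$$\Delta_{11'*}\alpha-\Delta_{01*}\alpha-\Delta_{01'*}\alpha
\ \in H^{4g-1+n}(\cC^{n+1})$$
is reduced, so vanishes by Lemma \ref{red}. We conclude by (b). \qed

\section{Decomposition}\label{S2}

\subsection{The $R$-matrix action}

Let $R(z)\in \mathrm{Id}+z\,\mathrm{End}(V)[[z]]$ be even and satisfy
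$R(z)R^*(-z)=\mathrm{Id}$. The group of such series acts on CohFTs
\cite{Giv,Tel}. We follow \cite[Section 2]{PPZ}. Let
$T(z)=z(\mathrm{Id}-R^{-1}(z))1\in z^2V[[z]]$, and let
\begin{equation}\label{transl}
(T\Omega)_{g,n}(v)=\sum_{m\geq0}\frac1{m!}\,\pi_{m*}\,
\Omega_{g,n+m}\big(v,T(\psi_{n+1}),\ldots,T(\psi_{n+m})\big)\, .
\end{equation}
Then $(R.\Omega)_{g,n}$ is a sum over stable graphs $\Gamma$, weighted by
$|\mathrm{Aut}(\Gamma)|^{-1}$, with $T\Omega$ at the vertices, $R^{-1}(\psi)$
on the legs, and
$$\frac{\eta^{-1}-R^{-1}(\psi')\,\eta^{-1}R^{-1}(\psi'')^t}{\psi'+\psi''}$$
on the edges. The action does not change the Frobenius algebra.

\subsection{Splitting}

\begin{prop}\label{split}
If the Frobenius algebra of $\Omega$ is a product $V'\times V''$, then
$$\Omega=R.(\Omega'\oplus\Omega'')$$
for an $R$-matrix and CohFTs $\Omega'$ on $V'$ and $\Omega''$ on $V''$.
\end{prop}

\pf Let $e'$ and $e''$ be the units of the factors. A tuple of vectors of
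$V'\cup V''$ is {\em mixed} if it has an entry in each factor. We must arrange
the vanishing of $\Omega$ on mixed tuples. The restrictions of $\Omega$ to
$V'$ and $V''$ are then CohFTs with units $e'$ and $e''$.\footnote{The classes
with $n=0$ are determined by the others:
$(2g-2)\,\Omega'_{g,0}=\pi_*(\psi\,\Omega'_{g,1}(e'))$.}

\medskip
\noindent{\em Genus $0$.} Suppose the mixed correlators with fewer than
$n=d+3$ entries vanish, where $d\geq1$. Let $a,a'\in V'$ and $b\in V''$. The
WDVV equation for $e',a,b,a'$ and a tuple $E$ of $d$ further entries reduces to
$$\la a,a',b,E\ra=\la e',aa',b,E\ra\, .$$
The same holds with the factors exchanged. Correlators with $n\geq4$ entries
vanish if an entry is $1=e'+e''$. Hence, all the mixed $n$-point correlators
are determined by the bilinear form
$$B(a,b)=\la e',\ldots,e',a,b\ra\, ,\qquad a\in V'\, ,\ b\in V''\, .$$

Define $u:V''\to V'$ by $\eta(a,ub)=B(a,b)$, and act by
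$$R=\exp\big((u+(-1)^{d+1}u^*)z^d\big)\, .$$
Correlators with fewer than $n$ entries are unchanged. The change of $B$ is
linear in $u$ and involves only the degree 0 part of $\Omega$, which vanishes
on mixed tuples. The only term in which no vertex is mixed has $u$ on the leg
carrying $b$. It equals
$$-\eta(a,ub)\int_{\oM_{0,n}}\psi^d=-B(a,b)\, .$$
So the mixed $n$-point correlators now vanish. The product of the
$R$-matrices over all $d$ converges $z$-adically. Since $H_*(\oM_{0,n})$ is
spanned by boundary strata \cite{Keel}, the mixed classes of the resulting
theory vanish in genus 0.

\medskip
\noindent{\em Higher genus.} No further action is needed. Suppose a mixed
class is nonzero. Choose the genus $g\geq1$ minimal, and then the degree $k$
minimal. In every term of the restriction of a mixed class to a boundary
divisor, some vertex is mixed. Therefore, the set of mixed tuples (together
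with the tuples containing 0) is rigid.

By Proposition \ref{merge}(a), $\Phi(v)\neq0$ for a mixed tuple, and we may
assume $v_0\in V'$. By (b), we may add entries $e''$ until more than $\nu$
entries lie in $V''$. By (c), we can then merge entries into $v_0$, keeping
$\Phi\neq0$, until at most $\nu$ other entries remain. An entry in $V''$ must
be merged, so the product is 0, a contradiction. \qed

A CohFT is {\em irreducible} if the generic algebra is local.

\begin{prop}\label{dec}
Let $A_1,\ldots,A_s$ be the local factors of the generic algebra of $\Omega$.
Over $L$, we have
$$\Omega^\tau=R.(\Omega^1\oplus\cdots\oplus\Omega^s)\, ,$$
where $\Omega^i$ is an irreducible CohFT on $A_i$.
\end{prop}

\pf The decomposition exists by Proposition \ref{split}. To prove
irreducibility, we use a standard property of the genus 0 action
\cite{Giv,FSZ}: the formal family of even algebras defined by the shifts of a
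theory is determined by Givental's Lagrangian cone. An $R$-matrix moves the
cone, so changes the family only by an isomorphism covering a formal change
of coordinates.

For the theory $\Omega^\tau$, the family is the base change of
$\prod A_i^{\mathrm{even}}$ by the Taylor expansion $L\to L[[t']]$,
$f(t)\mapsto f(t+t')$. Hence the generic algebra of $\Omega^\tau$ has exactly
$s$ local factors. The same is then true of $\bigoplus\Omega^i$, so each
summand contributes exactly one. \qed

\section{Weights on local Frobenius algebras}\label{S3}

\subsection{Weightings}

Let $A$ be a local supercommutative Frobenius algebra of dimension $N\geq2$
over an algebraically closed field of characteristic 0. Let $\m$ be the
maximal ideal, and let $\varepsilon(a)=\eta(a,1)$.

A {\em weighting} of $A$ is a basis $e_1,\ldots,e_N$ together with numbers
$q_i\in[0,1]$ satisfying:
\begin{enumerate}
\item[(i)] $\varepsilon(e_ie_je_l)=0$ whenever $q_i+q_j+q_l>1$,
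\item[(ii)] $\sum q_i=N/2$.
\end{enumerate}
Let $F^s$ be the span of the $e_i$ with $q_i\geq s$. The {\em weight} $q(v)$
is the largest $s$ for which $v\in F^s$, with $q(0)=\infty$. The weight of a
tuple is the sum of the weights of the entries.

By (i), $\eta(e_i,e_j)\neq0$ implies $q_i+q_j\leq1-q(1)$. Since $\eta$ is
nondegenerate, (ii) forces $q(1)=0$ and forces the weights to be symmetric
under $q\mapsto1-q$. Therefore,
\begin{equation}\label{filt}
(F^s)^\perp=F^{>1-s}\, ,\qquad F^s\cdot F^{s'}\subset F^{s+s'}\, ,\qquad
q(e^i)=1-q_i\, ,
\end{equation}
where $e^i$ is the dual basis.

Weightings exist. Let $J$ be maximal among the $\Z/2$-graded ideals with
$J\subset J^\perp$. Then $J\neq0$, since the socle is such an ideal, so
$J^\perp\subset\m$. If $\m$ did not annihilate $M=J^\perp/J$, the last nonzero
submodule $\m^lM$ would be isotropic, contradicting maximality. Hence
$J^\perp\cdot J^\perp\subset J$. We obtain a weighting by giving $J$,
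$J^\perp/J$, and $A/J^\perp$ the weights $1$, $\frac12$, and $0$.

The vectors $(q_i)$ which occur form a finite union of compact polytopes. So
there is a weighting which minimizes $\sum q_i^2$. We fix such a {\em minimal
weighting}.

\subsection{The graded algebra}

Let $\Ab=\mathrm{gr}_FA$. It is a local Frobenius algebra graded by
$[0,1]$, with maximal ideal $\mb$ and with socle spanned by an element
$\omega$ of weight 1. A homogeneous map has {\em weight $s$} if it raises
weights by $s$.

\begin{lemma}\label{pert}
Let $e_i$ be a homogeneous basis of $\Ab$ with weights $q_i$. Let $\delta_i$
be real numbers with sum $0$ for which
\begin{enumerate}
\item[$\bullet$] $\delta_i+\delta_j+\delta_l\leq0$ whenever
$\varepsilon(e_ie_je_l)\neq0$ in $\Ab$,
\item[$\bullet$] $q_i+s\delta_i\in[0,1]$ for small $s>0$.
\end{enumerate}
Then $\sum q_i\delta_i\geq0$.
\end{lemma}

\pf Lift the basis to $A$. If $\varepsilon(e_ie_je_l)\neq0$ in $A$, then
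either $q_i+q_j+q_l<1$ or $\varepsilon(e_ie_je_l)\neq0$ in $\Ab$. So the
numbers $q_i+s\delta_i$ define a weighting for small $s>0$. We conclude by
minimality. \qed

\begin{prop}\label{alg}
For a minimal weighting, the following hold.
\begin{enumerate}
\item[(a)] If $N\geq3$, then $\Ab$ is generated in weights at most $\frac12$.
\item[(b)] $\Ab$ has no nonzero even derivation of negative weight.
\item[(c)] Suppose $\mb$ is not principal. Let $f:\Ab\otimes\Ab\to\Ab$ be
supersymmetric and homogeneous of weight less than $-1$, with $f(1,\cdot)=0$ and
$$f(ab,c)+f(a,b)\,c=f(a,bc)+a\,f(b,c)\, .$$
Then $f=0$.
\end{enumerate}
\end{prop}

Part (b) is an instance of a principle of Kirwan \cite{Kir}: an optimal
one-parameter subgroup remains optimal for the limit point.

\medskip
\pf (a) Suppose $\mb/\mb^2$ is nonzero in weight $q>\frac12$. There are
$x\in\mb$ of weight $q$ and $z$ of weight $1-q$ with $\eta(z,x)=1$ and
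$\eta(z,\mb^2)=0$. Since $N\geq3$, we have $\mb^2\neq0$, so $z\in\mb$. Both
$\eta(z,1)$ and $\eta(z,z)$ vanish by weight. Complete $1,x,z$ to a
homogeneous basis using elements of $\mb\cap z^\perp$. Let $\delta$ equal $1$
on $z$, $-1$ on $x$, and 0 elsewhere. The only triple containing $z$ with
nonzero trace is $(z,x,1)$. But $\sum q_i\delta_i=1-2q<0$, which contradicts
Lemma \ref{pert}.

\medskip
(b) Let $D\neq0$ be such a derivation. The automorphism $\exp(D)$ preserves
$\varepsilon$ and carries the filtration $F$ of $\Ab$ to a filtration
$F'\neq F$. Choose a basis $b_i$ adapted to both, with weights $q_i$ and
$q_i'$. Let $e_i$ be the component of $b_i$ of weight $q_i$, and let
$\delta_i=q'_i-q_i$. If $\varepsilon(e_ie_je_l)\neq0$, then $q_i+q_j+q_l=1$
and $\varepsilon(b_ib_jb_l)\neq0$, so $q_i'+q_j'+q_l'\leq1$. The weights
$q_i'$ are a permutation of the $q_i$. Hence $\sum\delta_i=0$ and
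$$\sum q_i\delta_i=-\tfrac12\sum\delta_i^2<0\, ,$$
which contradicts Lemma \ref{pert}.

\medskip
(c) Suppose $f\neq0$. Let $I$ be the ideal generated by the values of $f$,
and let $\ell$ be a nonzero homogeneous linear form on $I/\mb I$. Then
$t=\ell\circ f$ is a nonzero supersymmetric form on $\mb$ satisfying
$t(ab,c)=t(a,bc)$. It is supported on pairs of a fixed total weight greater
than 1. The formula $\eta(\phi(a),b)=t(a,b)$ defines a nonzero module map
$$\phi:\mb\to\Ab/(\omega)$$
of negative weight.

If some $\phi(y)$ is a unit, the identity $\phi(y)a=\pm\phi(a)y$ shows
$\mb=(y,\omega)=(y)$, which is excluded. So $\phi$ takes values in
$M=\mb/(\omega)$. By symmetry, $\phi(\omega)=0$. Thus $\phi$ is a nilpotent
module endomorphism of $M$, self-adjoint up to sign. After passing to the
last nonzero power, we may assume $\phi^2=0$. Then
$$\mathrm{im}\,\phi\subset\ker\phi=(\mathrm{im}\,\phi)^\perp\subset M\, .$$

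Choose a homogeneous basis of $\Ab$ consisting of $1$, $\omega$, and lifts to
$\mb\cap1^\perp$ of a basis of $M$ adapted to the above flag. Let $\delta$
equal $1$ on $\mathrm{im}\,\phi$, $-1$ on $M/\ker\phi$, and 0 elsewhere. The
first condition of Lemma \ref{pert} holds for triples containing $1$ or
$\omega$ by orthogonality. Consider another triple $(a,b,c)$ with nonzero
trace and $a=\phi(a')$. We have
$$\varepsilon(abc)=\pm\varepsilon(a'\phi(b)c)=\pm\varepsilon(a'b\,\phi(c))\, ,$$
so $b,c\notin\ker\phi$, and $\delta$ sums to $-1$ on the triple. Since $\phi$
has negative weight, the second condition holds and $\sum q_i\delta_i<0$.
Again, Lemma \ref{pert} is contradicted. \qed

\subsection{Generators}\label{gens}

We fix homogeneous elements of $\mb$ which generate $\Ab$, together with
lifts to $A$. Both will be called {\em generators}. If $N\geq3$, the
generators are chosen of weight at most $\frac12$. If $N=2$, the algebra is
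even, and there is a single generator $\omega$, of weight 1, with
$\omega^2=0$. In either case, $F^s$ is spanned by the monomials in the
generators whose factors have total weight at least $s$.

If $A$ has a nonzero odd part, then $\mb$ is not principal: the exterior
algebra on one generator has no even Frobenius form.

\section{Vanishing analysis}\label{S4}

\subsection{Overview}

Consider an irreducible CohFT of rank $N\geq2$. Throughout Section \ref{S4},
$\Omega$ denotes the {\em generic shift} of the theory, defined over $L$. The
Frobenius algebra $A$ of $\Omega$ is local. We fix a minimal weighting of $A$
and let $c=c(A)$.

\begin{prop}\label{van}
If $(v_1,\ldots,v_n)$ has weight $w$, then $\Omega_{g,n}(v_1,\ldots,v_n)$
vanishes in degrees less than $2c\,(g-1+w)$.
\end{prop}

By \eqref{filt}, each term $e_i\otimes e^i$ of $\eta^{-1}$ has weight 1. So
the quantity $g-1+w$ is additive over the vertices of a stable graph. The
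case $n=0$ follows from the case $n=1$ by the unit axiom.

\subsection{Genus 0}\label{S4a}

\subsubsection{Transversality}

The derivations $\partial/\partial t_a$ extend uniquely to $L$. An even
vector $y=\sum y_ae_a\in A$, written in the original constant basis of $V$,
defines a derivation $\partial_y=\sum y_a\,\partial/\partial t_a$. It acts on
$A=V\otimes L$, kills $1$, and preserves $\eta$. By the definition of the
shift,
\begin{equation}\label{der}
\la y,a_1,\ldots,a_n\ra=\partial_y\la a_1,\ldots,a_n\ra
-\sum_{i=1}^n\la a_1,\ldots,\partial_ya_i,\ldots,a_n\ra\, .
\end{equation}

\begin{lemma}\label{trans}
If $A$ is even, then $\partial_yF^s\subset F^{s+q(y)-1}$ for every
generator $y$.
\end{lemma}

\pf Suppose not. Let $h>1$ be the smallest number satisfying
$\partial_yF^s\subset F^{s+q(y)-h}$ for all $s$ and all generators $y$. Since
$q(y)-h<0$, each $\partial_y$ induces an $L$-linear operator $r_y$ on $\Ab$
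of weight $q(y)-h$. Not all the $r_y$ are 0. By differentiating the identity
$\eta(a,b)=0$ for $q(a)+q(b)>1$, we see $r_y$ is skew-adjoint.

Let $y\neq y'$ be generators. Then $N\geq3$, so $r_y(y')=0$ by weight. If
$(y,y',a,b)$ has weight $h+1$, then $\la y',a,b\ra=0$, and \eqref{der} gives
$$\la y,y',a,b\ra=\eta\big([r_y,y']\,a,\,b\big)\, ,$$
where the right side is evaluated in $\Ab$ and $y'$ acts by multiplication.
The left side is symmetric in $y$ and $y'$. Hence, the operators
$$\widehat y=y+\epsilon\, r_y\quad\text{on}\quad\Ab[\epsilon]/(\epsilon^2)$$
commute.

For a monomial $p$ in the generators, write
$p(\widehat y)=p(y)+\epsilon B_p$. Since the $r_y$ are skew-adjoint, so is
$B_p$. If $p$ has total weight greater than 1, then $p(y)=0$, so $B_p$
commutes with every generator. Then $B_p$ is multiplication by $B_p(1)$,
hence self-adjoint, hence 0. If $p$ has total weight at most 1, then $B_p(1)$
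has negative weight. So $B_p(1)=0$ for all $p$. Finally,
$$r_y\big(p(y)\big)=B_{yp}(1)-y\,B_p(1)=0\, .$$
All the $r_y$ vanish, a contradiction. \qed

\subsubsection{Proof of Proposition \ref{van} in genus 0}

Since $H_*(\oM_{0,n})$ is spanned by boundary strata, we need only prove
\begin{equation}\label{g0}
\la a_1,\ldots,a_{d+3}\ra=0\quad\text{if}\quad\sum q(a_i)>1+d/c\, .
\end{equation}
For even $A$, we will prove \eqref{g0} with $c=1$, also when $N=2$. The case
$d=0$ is the definition of a weighting.

Let $d\geq1$ be minimal for which \eqref{g0} fails. Let $w>1+d/c$ be the
largest weight of a nonzero correlator with $d+3$ entries. The correlators of
weight $w$ induce a nonzero supersymmetric form $\Theta$ on $\Ab$. It
vanishes if an entry is $1$.

Consider a WDVV equation with $d+4$ entries of total weight $w$. By the
minimality of $d$, the terms in which both factors have at least 4 entries
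vanish. Hence, for every tuple $E$ of $d$ entries,
\begin{equation}\label{wdvv}
\Theta(ab,x,x',E)+\Theta(a,b,xx',E)=\Theta(ax,b,x',E)+\Theta(a,x,bx',E)\, .
\end{equation}
Let $b$ be a generator. Modulo terms with a generator in one of the first
three positions, \eqref{wdvv} moves the factor $b$ from the first entry to
the third. We repeat until the first entry is $1$. So every value
$\Theta(a,x,x',E)$ is a combination of values with the same $E$ and with one
of the other three entries a generator. By symmetry and iteration,
\begin{equation}\label{km}
\Theta(y_1,\ldots,y_{d+1},a,b)\neq0
\end{equation}
for some generators $y_i$ and some $a,b\in\Ab$.

\medskip
\noindent$\bullet$ Suppose $A$ is even, so $w>1+d$. Apply \eqref{der} to
\eqref{km} with $y=y_1$. By Lemma \ref{trans}, every correlator on the right
side has $d+2$ entries and weight at least $w-1>d$. All vanish by the
minimality of $d$, a contradiction.

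\medskip
\noindent$\bullet$ Suppose $A$ is not even, so $w>1+\frac32d$. Define $f$ by
$$\eta(f(a,b),x)=\Theta(a,b,x,y_1,\ldots,y_d)\, .$$
By \eqref{wdvv}, $f$ satisfies the identity of Proposition \ref{alg}(c). The
weight of $f$ is
$$1-w+\sum_{i=1}^dq(y_i)\ <\ -\tfrac32d+\tfrac12d\ \leq\ -1\, .$$
Since $\mb$ is not principal, $f=0$, which contradicts \eqref{km}. \qed

\subsection{Higher genus}\label{S4b}

Suppose Proposition \ref{van} is false. Choose a counterexample with $g\geq1$
minimal, and then with the degree $k$ minimal. Let $\cI$ be the set of
nonempty tuples whose weight $w$ satisfies
\begin{equation}\label{viol}
k<2c\,(g-1+w)\, .
\end{equation}
Merging does not decrease the weight, so $\cI$ is closed under merging.

The set $\cI$ is rigid. Indeed, in each term of the restriction of $\mu(v)$
to a boundary divisor, some vertex satisfies the corresponding inequality
\eqref{viol}, by additivity. The term vanishes unless that vertex has genus
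$g$ and carries the entire degree $k$.

By Proposition \ref{merge}(a), $\Phi$ is not identically 0 on $\cI$. We will
derive a contradiction. Recall $\nu=k-2g+1$.

\subsubsection{The basic estimate}

Let $N\geq3$, and let $v\in\cI$ satisfy $\Phi(v)\neq0$. We perform three
operations, each of which preserves the nonvanishing of $\Phi$ and does not
decrease the weight:
\begin{enumerate}
\item[(i)] replace the entries by monomials in the generators, using Section
\ref{gens} and multilinearity,
\item[(ii)] separate the monomials into their factors, using Proposition
\ref{merge}(b),
\item[(iii)] merge entries into the first entry, using Proposition
\ref{merge}(c).
\end{enumerate}
The result is a tuple
\begin{equation}\label{normal}
(v_0,y_1,\ldots,y_n)\, ,\qquad n\leq\nu\, ,
\end{equation}
with $v_0\neq0$, where each $y_i$ is a generator or $1$. Since $q(v_0)\leq1$
and $q(y_i)\leq\frac12$, the weight of $v$ satisfies
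\begin{equation}\label{est}
w\leq1+\nu/2\, ,\qquad\text{or equivalently}\qquad k\geq2(g-1+w)-1\, .
\end{equation}

\subsubsection{Algebras with an odd part}

Here, $N\geq3$ and $c=\frac23$. Inequalities \eqref{viol} and \eqref{est}
give $g-1+w<\frac32$, so $k<2$. But $H^1(\oM_{g,n})=0$, and a class of degree
0 which vanishes on the divisor of non-separating nodes is 0. We have a
contradiction.

\subsubsection{Even algebras of dimension at least 3}

Here, $c=1$, and \eqref{viol} reads $w>\frac12(\nu+1)$. Since $A$ is even,
$k$ is even and $\nu$ is odd.

A tuple of the form \eqref{normal} with $n<\nu$ has weight at most
$\frac12(\nu+1)$, so does not lie in $\cI$. Let $w$ be the largest weight of
a tuple of $\cI$ with $\Phi\neq0$. The maximum is attained by a tuple
\eqref{normal}, necessarily with $n=\nu\geq1$. Choose $\alpha$ with
$$\Phi(v_0,y_1,\ldots,y_n;\alpha)\neq0\, .$$
Merging $y_i$ into $v_0$ yields a shorter tuple of $\cI$, so $v_0y_i=0$. By
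Lemma \ref{red} and Proposition \ref{merge}(b), we may take $\alpha$ reduced.

Let $w'=w-\sum_{i\geq2}q(y_i)$. Then
$$w'>\tfrac12(\nu+1)-\tfrac12(\nu-1)=1\, .$$
By the maximality of $w$, the expression
$$B(v,a)=\Phi(v,a,y_2,\ldots,y_n;\alpha)$$
vanishes for $q(v)+q(a)>w'$. It therefore induces a nonzero bilinear form on
$\Ab$ supported in total weight $w'$. Write $B(v,a)=\eta(v,Da)$. By
Proposition \ref{merge}(d),
$$B(v,aa')=B(va,a')+B(va',a)\, .$$
So $D$ is a nonzero derivation of $\Ab$ of weight $1-w'<0$, which contradicts
Proposition \ref{alg}(b).

\subsubsection{Algebras of dimension 2}

Here, $c=\frac23$, and $k$ is again even. Choose a shortest tuple $v\in\cI$
with $\mu(v)\neq0$ and with entries in the basis $\{1,\omega\}$. Then
$\Phi(v)\neq0$. By the unit axiom, either $v=(1)$ or
$v=(\omega,\ldots,\omega)$. In the first case, Proposition \ref{merge}(c)
gives $k\geq2g-1$, which contradicts \eqref{viol}.

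Let $v=(\omega,\ldots,\omega)$ have $n+1$ entries. Inequality \eqref{viol}
reads
$$3k<4(g+n)\, .$$
Since $\omega^2=0$, we have $n\leq\nu$, and $\Phi(v;\alpha)\neq0$ for a
reduced class $\alpha$. After averaging, we may assume $\alpha$ is
$S_n$-invariant.

If $n=\nu$, then $n$ is odd, and Proposition \ref{merge}(d) applied to
$(1,\omega,\omega,\ldots,\omega)$ gives $0=2\,\Phi(v;\alpha)$. So $n<\nu$, or
equivalently $k\geq2g+n$. On the other hand, Lemma \ref{red} gives
$$2(3g-2+n)-k\leq6g-3\, .$$
Since $k$ is even, $k\geq2n$. Together, the two bounds yield
$$3k\geq2(2g+n)+2n=4(g+n)\, ,$$
a contradiction. The proof of Proposition \ref{van} is complete. \qed

\section{Applications}

\subsection{Proofs of the theorems}

Let $\Omega$ be a CohFT with $c=c(\Omega)$, and let
$$\Omega^\tau=R.(\Omega^1\oplus\cdots\oplus\Omega^s)$$
be the decomposition of Proposition \ref{dec}. The vertices of the graph sum
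carry the classes $T\Omega^i$. There are two cases.

\begin{enumerate}
\item[$\bullet$] If $\Omega^i$ has rank 1, then $\Omega^i$ is tautological by
Teleman's classification \cite{Tel}. So $T\Omega^i$ is tautological.
\item[$\bullet$] If $\Omega^i$ has rank at least 2, then Proposition
\ref{van} applies to the generic shift of $\Omega^i$. After setting the shift
parameters to 0, we see $\Omega^i_{h,m}$ vanishes in degrees less than
$2c(h-1)$. Since $T(z)$ is divisible by $z^2$, the operation \eqref{transl}
does not lower degrees. So $(T\Omega^i)_{h,m}$ vanishes in the same range.
\end{enumerate}

\noindent{\em Proof of Theorem \ref{T3}.} Only the second case occurs. Each
edge raises the degree by at least 2. A graph $\Gamma$ therefore contributes
only in degrees at least
$$\sum_{v\in\mathrm V(\Gamma)}2c\,(g(v)-1)+2\,|\mathrm E(\Gamma)|
\ \geq\ 2c\,(g-1)\, .$$
The claim for $\Omega$ follows by setting $\tau=0$. \qed

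\noindent{\em Proof of Theorem \ref{T2}.} The graphs which contribute on
$\cM^{\rt}_{g,n}$ have one vertex of genus $g$, and all other vertices have
genus 0. All cohomology in genus 0 is tautological \cite{Keel}. In degrees
less than $2c(g-1)$, only the summands of rank 1 contribute at the genus $g$
vertex. So the restriction of $\Omega^\tau_{g,n}$ is an $L$-linear combination
of tautological classes. Since the tautological subspace is defined over
$\Q$, every Taylor coefficient in $\tau$ is tautological. \qed

\noindent{\em Proof of Theorem \ref{T1}.} The Gromov-Witten classes of $X$
form a CohFT over the fraction field of the Novikov ring. The classes
\eqref{gw} are linear combinations of the coefficients of the shift in the
Novikov variables and $\tau$. We have $c(\Omega)\geq\frac23$ always, and
$c(\Omega)=1$ in case (ii). We conclude by Theorem \ref{T2}. \qed

\subsection{A formula on $\cM_g$}

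Let $e_1,\ldots,e_r$ be the idempotents of the factors of dimension 1 of the
generic algebra of $\Omega$, and let $\Delta_i=\eta(e_i,e_i)^{-1}$.

\begin{corollary}\label{C4}
There exist constants $s_{i,m}\in L$, independent of $g$, for which
$$\Omega^\tau_{g,0}\big|_{\cM_g}=\sum_{i=1}^r\Delta_i^{g-1}
\exp\Big(\sum_{m\geq1}s_{i,m}\,\kappa_m\Big)$$
holds in degrees less than $2c(\Omega)(g-1)$, for every $g\geq2$.
\end{corollary}

\pf Only the trivial graph contributes on $\cM_g$, and only the summands of
rank 1 contribute in the stated degrees. By \cite{Tel}, the restriction of
such a summand $T\Omega^i$ to $\cM_g$ has the displayed form. \qed

The class $\lambda_g\lambda_{g-1}$ vanishes on the boundary of $\oM_g$ and
pairs with classes of degree $2g-4$. If $c(\Omega)=1$, Corollary \ref{C4}
therefore evaluates all the integrals
$$\int_{\oM_g}\lambda_g\lambda_{g-1}\cdot\alpha\cdot\Omega^\tau_{g,0}
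=\sum_{i=1}^r\Delta_i^{g-1}\int_{\oM_g}\lambda_g\lambda_{g-1}\cdot\alpha\cdot
\exp\Big(\sum_{m\geq1}s_{i,m}\,\kappa_m\Big)$$
for $\alpha\in H^*(\oM_g)$, exactly as in the semisimple case.

\end{document}
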